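\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{sp}}

\begin{document}
\title{Rooted-tree Decompositions with Matroid Constraints and Non-uniform Demands, and the Packing of Steiner Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Katoh and Tanigawa characterized the graphs that decompose into rooted-trees so that, at every vertex, the roots of the trees through that vertex form a base of a given matroid of rank $k$. We remove the requirement that every vertex receive a base, in two ways.

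First, each vertex may demand an independent set of any prescribed size. We show that counting conditions still characterize decomposability, provided that the vertices of less than maximum demand obey a degree bound. The bound cannot be raised by one, and the theorem of Katoh and Tanigawa is the case of constant demand.

Second, let the graph be arbitrary, and let only a set of terminals, which includes the roots, demand bases. We show that the trees exist if every cut separating the terminals has at least three times the obviously necessary number of edges, plus $O(\log^2k)$. The factor $3$ is optimal. As an application, every $(3k+O(\log^2k))$-edge-connected terminal set has $k$ edge-disjoint Steiner trees. For large $k$ this improves the bound $5k+4$ of DeVos, McDonald and Pivotto towards Kriesell's conjecture.
\end{abstract}

\section{Introduction}
The theorems of Tutte~\cite{Tutte} and Nash-Williams~\cite{NW61,NW64} determine when a graph contains, or decomposes into, $k$ edge-disjoint spanning trees. Katoh and Tanigawa~\cite{KT} extended them to trees that need not be spanning. Each tree carries a commodity from its root, the commodities form a matroid, and every vertex has to receive a base.

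In their concluding remarks they proposed letting the number of independent commodities depend on the vertex, and they observed that this problem is NP-hard. We give an exact solution for decompositions under a sharp degree bound. We then drop all degree hypotheses and determine the optimal factor of connectivity when each vertex demands either a base or nothing.

\subsection{Rooted-tree Decompositions with Demands}
Graphs are finite and loopless, and may have parallel edges. Let $G=(V,E)$ be a graph, let $R$ be a multiset of vertices, called {\em roots}, and let $\cM$ be a matroid on $R$ with rank function $\rk$. Copies of a vertex are distinct elements of $R$. We write $R_v$ and $R_X$ for the roots located at $v\in V$ and in $X\subseteq V$. For $F\subseteq E$, let $V(F)$ be the set of ends of edges in $F$, and let $R_F=R_{V(F)}$.

A {\em packing} is a family $(T_x)_{x\in R}$ of edge-disjoint trees in which $T_x$ contains the vertex of the root $x$. A tree may consist of that vertex alone. A packing is a {\em decomposition} if it uses every edge. For a packing we put
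\[
B_v=\{x\in R\mid v\in V(T_x)\}\qquad(v\in V).
\]

\begin{theorem}[Katoh and Tanigawa~\cite{KT}]\label{thm:KT}
Let $\cM$ have rank $k$. There is a decomposition in which every $B_v$ is a base if and only if every $R_v$ is independent, $|F|+|R_F|\le k|V(F)|-k+\rk(R_F)$ for every non-empty $F\subseteq E$, and $|E|+|R|=k|V|$.
\end{theorem}

For a {\em demand} function $d:V\to\mathbb Z_{\ge0}$, let $d(X)=\sum_{v\in X}d(v)$ and $d^*(X)=\max_{v\in X}d(v)$, with $d^*(\emptyset)=0$. Our first theorem is the following.

\begin{theorem}\label{thm:demand}
Let $d:V\to\mathbb Z_{\ge0}$ have maximum value $k$, and suppose that
\begin{equation}\label{eq:deg}
\deg_G(v)\le 2\,(d(v)-|R_v|)\qquad\text{whenever } d(v)<k.
\end{equation}
Then there is a decomposition in which every $B_v$ is an independent set of size $d(v)$ if and only if the following three conditions hold:
\begin{description}
\item[(D1)] $R_v$ is independent and $|R_v|\le d(v)$ for each $v\in V$;
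\item[(D2)] $|F|+|R_F|\le d(V(F))-\max\{0,\ d^*(V(F))-\rk(R_F)\}$ for each non-empty $F\subseteq E$;
\item[(D3)] $|E|+|R|=d(V)$.
\end{description}
\end{theorem}

If $d$ is constant and equal to the rank of $\cM$, then \eqref{eq:deg} is void and we recover Theorem~\ref{thm:KT}. The theorem becomes false if a single vertex may exceed \eqref{eq:deg} by one (Proposition~\ref{prop:deg}).

\subsection{Packings for a Set of Terminals}
Since the problem is NP-hard without \eqref{eq:deg}, for general graphs one asks how much edge-connectivity guarantees a packing. Let $S\subseteq V$ be a set of {\em terminals}. A set $X\subseteq V$ {\em separates} $S$ if $X\cap S$ and $S\setminus X$ are non-empty. Let $\delta(X)$ be the set of edges with exactly one end in $X$. If every terminal is to receive a base, then clearly $|\delta(X)|\ge k-\rk(R_X)$ for every such $X$. Our second theorem is a converse.

\begin{theorem}\label{thm:terminal}
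Let $G$ be any graph, let $S$ contain all the roots, let $\cM$ have rank $k\ge1$, and let every $R_v$ be independent. Suppose that one of the following holds:
\begin{description}
\item[(i)] $|\delta(X)|\ge 3\,(k-\rk(R_X))+12(\log_2k+3)^2$ for every $X$ separating $S$;
\item[(ii)] $|\delta(X)|\ge 76\,(k-\rk(R_X))$ for every $X$ separating $S$.
\end{description}
Then there is a packing in which $B_v$ is a base for every $v\in S$.
\end{theorem}

The factor $3$ in (i) cannot be lowered, even if the additive term is replaced by any function that is $o(k)$ (Proposition~\ref{prop:three}). We have not tried to optimize the constants $12$ and $76$.

\subsection{Related Works}
Durand de Gevigney, Nguyen and Szigeti~\cite{DNS} proved a directed counterpart of Theorem~\ref{thm:KT}. It was extended to reachability by Cs.~Kir\'aly~\cite{Kiraly}, to mixed hypergraphs by Fortier et al.~\cite{FKLST}, to reachability in mixed graphs by Gao and Yang~\cite{GY}, and to bounds on the number of arborescences by H\"orsch, Peyrille and Szigeti~\cite{HPS}. In all of these results a vertex receives a base of all the roots that can reach it. In a connected undirected graph the demand is therefore constant.

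Without a matroid, non-uniform demands were treated by Bang-Jensen, Frank and Jackson~\cite{BFJ}, for digraphs in which the vertices of low demand have out-degree at most their in-degree. Theorem~\ref{thm:directed} below is a common generalization of their theorem and that of~\cite{DNS}. Splitting off a vertex of least demand and restoring it afterwards is a known approach to their theorem; see Post and Swamy~\cite{PS}. With a matroid, the commodities passing through the restored vertex may be dependent, and we introduce a request procedure to prevent this.

The proof of Theorem~\ref{thm:terminal} builds on several earlier ideas. Deleting edges until each lies in a tight cut is the starting point of Lau~\cite{Lau}, and the uncrossing argument is the one used by Jain~\cite{Jain}. Kriesell~\cite{Kr09} studied non-terminals that form cubic trees. Frank, T.~Kir\'aly and Kriesell~\cite{FKK} obtained the factor $3$ for Steiner trees when no two non-terminals are adjacent. DeVos, McDonald and Pivotto~\cite{DMP} brought iterated rounding to the problem. Our rounding lemma combines the argument of Beck and Fiala~\cite{BF} with the iterative refinement of Linhares, Olver, Swamy and Zenklusen~\cite{LOSZ}. The main new step is to treat all the tight cuts simultaneously, through local choices whose influence is bounded.

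\subsection{Applications to Steiner Tree Packing}
The set $S$ is {\em $\lambda$-edge-connected} if $|\delta(X)|\ge\lambda$ for every $X$ separating $S$. An {\em $S$-tree} is a tree containing $S$. Kriesell~\cite{Kr03} conjectured that $\lambda=2k$ guarantees $k$ edge-disjoint $S$-trees. The values known to suffice are $24k$ by Lau~\cite{Lau}, $6.5k$ by West and Wu~\cite{WW}, and $5k+4$ by DeVos, McDonald and Pivotto~\cite{DMP}. The last is the best that we know of.

An {\em $S$-path} has both ends, and no other vertex, in $S$. The {\em pattern} of a family of edge-disjoint $S$-paths is the graph on $S$ with one edge joining the ends of each path. An {\em $S$-connector} is the union of such a family with a connected pattern, so it contains an $S$-tree. West and Wu showed that $\lambda=3k-1$ does not guarantee $k$ edge-disjoint $S$-connectors, and conjectured that $3k$ does. This was disproved by \v Cada, Kabela, Kaiser and Vr\'ana~\cite{CKKV}, while $6k+6$ suffices by~\cite{DMP}. We show that the conjecture is asymptotically correct.

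\begin{corollary}\label{cor:steiner}
Let $k\geq 1$. If $S$ is $\bigl(3k+12(\log_2k+3)^2\bigr)$-edge-connected in $G$, then $G$ has $k$ edge-disjoint $S$-connectors, and hence $k$ edge-disjoint $S$-trees.
\end{corollary}

This bound is smaller than $5k+4$ for all $k\ge1024$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Sections~\ref{sec:demand} and~\ref{sec:terminal} prove Theorems~\ref{thm:demand} and~\ref{thm:terminal}, and can be read independently. Section~\ref{sec:sharp} gives the examples showing sharpness, and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
The span of $I\subseteq R$ in $\cM$ is denoted by $\spn(I)$, and a {\em flat} is a set equal to its span. The set of edges with both ends in $X$ is $E[X]$. In a digraph, $\rho(X)$ and $\sigma(X)$ count the arcs entering and leaving $X$. We write $[P]$ for $1$ if the statement $P$ holds and for $0$ otherwise.

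Two sets $X,Y$ {\em cross} if $X\cap Y$, $X\setminus Y$ and $Y\setminus X$ are all non-empty. A family is {\em laminar} if no two members cross. The {\em children} of a member are the maximal members properly contained in it. For a partition $\cP$ of a vertex set $Z$ of a graph $H$, let $e_H(\cP)$ count the edges with both ends in $Z$ that join different parts.

Besides Menger's theorem we use the following two results.

\begin{proposition}[Hakimi~\cite{Hakimi}]\label{prop:hakimi}
Let $\mu:V\to\mathbb Z_{\ge0}$. The graph $G$ has an orientation with $\rho(v)=\mu(v)$ for all $v$ if and only if $|E|=\mu(V)$ and $|E[X]|\le\mu(X)$ for all $X\subseteq V$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 5.1 and its proof]{KT}}; see also \cite{DNS}]\label{prop:dual}
Let $H$ be a graph with roots $R$, let $\cM$ have rank $k$, and let every $R_v$ be independent. If $e_H(\cP)\ge\sum_{Y\in\cP}(k-\rk(R_Y))$ for every partition $\cP$ of $V(H)$, then $H$ has a packing in which every $B_v$ is a base.
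\end{proposition}

For the free matroid on $k$ copies of one vertex, Proposition~\ref{prop:dual} is the Tutte--Nash-Williams theorem.

\section{Proof of Theorem~\ref{thm:demand}}\label{sec:demand}
We first translate (D2) into the cut condition
\begin{equation}\label{eq:cut}
\rho(X)+\rk(R_X)\ge d^*(X)\qquad\text{for all }X\subseteq V.
\end{equation}

\begin{lemma}\label{lem:count}
Assume (D1), and let $G$ be oriented so that $\rho(v)=d(v)-|R_v|$ for all $v$. Then (D2) is equivalent to \eqref{eq:cut}.
\end{lemma}
\begin{proof}
We have $\rho(X)=d(X)-|R_X|-|E[X]|$. Hence \eqref{eq:cut} for $X=V(F)$, together with $\rho(X)\geq 0$, gives (D2) for $F$.

Conversely, let $v$ have the largest demand in $X$, and let $C$ be the vertex set of the component of $G[X]$ containing $v$. The inequality \eqref{eq:cut} holds for $C$, by (D2) for $E[C]$ if $|C|\ge2$ and by (D1) otherwise. Since $\rho(X)\ge\rho(C)$ and $R_X\supseteq R_C$, it holds for $X$.
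\end{proof}

\begin{proof}[Proof of the necessity of Theorem~\ref{thm:demand}]
Condition (D1) holds because $R_v\subseteq B_v$. Orient each tree away from its root. Then $\rho(v)=d(v)-|R_v|$, and summing over $v$ gives (D3). If $v\in X$, then at most $\rk(R_X)$ elements of $B_v$ lie in $R_X$, and the tree of every other element has an arc entering $X$. So \eqref{eq:cut} holds, and (D2) follows from Lemma~\ref{lem:count}.
\end{proof}

The sufficiency comes from a theorem on digraphs. In a packing of a digraph, each $T_x$ is required to be directed away from $x$.

\begin{theorem}\label{thm:directed}
Let $D=(V,A)$ be a digraph with roots $R$ such that every $R_v$ is independent, and let $d:V\to\mathbb Z_{\ge0}$ have maximum value $k$. Suppose that \eqref{eq:cut} holds and that $\sigma(v)\le\rho(v)$ whenever $d(v)<k$. Then $D$ has a packing in which every $B_v$ is independent and $|B_v|\ge d(v)$.
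\end{theorem}

We may assume $k\ge1$. A {\em network} is a digraph in which each vertex $v$ has a set $I_v\subseteq R$ and a demand $d(v)\in\{0,\dots,k\}$. Put $I_X=\bigcup_{v\in X}I_v$ and $f(X)=\rho(X)+\rk(I_X)$. The network is {\em feasible} if
\begin{description}
\item[(N1)] $\sigma(v)\le\rho(v)$ whenever $d(v)<k$, and
\item[(N2)] $f(X)\ge d^*(X)$ for every vertex set $X$.
\end{description}
A set with equality in (N2) is {\em tight}.

\begin{lemma}\label{lem:uncross}
For tight sets $X,Y$ of a feasible network, one of the following holds:
\begin{description}
\item[(a)] $X\cap Y$ and $X\cup Y$ are tight, and no arc joins $X\setminus Y$ and $Y\setminus X$;
\item[(b)] $X\setminus Y$ and $Y\setminus X$ are tight, and no arc joins $X\cap Y$ and the complement of $X\cup Y$.
\end{description}
In particular, (a) holds if some arc enters both sets or leaves both sets.
\end{lemma}
\begin{proof}
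Let $c_1$ and $c_2$ count the arcs, in either direction, that are excluded in (a) and (b), respectively. Suppose first that $d^*(X\cap Y)=\min\{d^*(X),d^*(Y)\}$. Then $d^*(X)+d^*(Y)=d^*(X\cap Y)+d^*(X\cup Y)$, and (a) follows from (N2) and
\[
f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)+c_1.
\]
Otherwise $d^*(X\setminus Y)=d^*(X)$, $d^*(Y\setminus X)=d^*(Y)$ and $d^*(X\cap Y)<k$. By (N1) we have $\rho(X\cap Y)\ge\sigma(X\cap Y)$. Now (b) follows from (N2), the monotonicity of the rank, and the identity
\[
\rho(X)+\rho(Y)=\rho(X\setminus Y)+\rho(Y\setminus X)+c_2+\rho(X\cap Y)-\sigma(X\cap Y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:split}
Let $zy$ be an arc of a feasible network with $d(z)=0$. There is an arc $uz$ such that the network remains feasible when $uz,zy$ are replaced by $uz',z'y$, where $z'$ is a new vertex with $I_{z'}=I_z$ and $d(z')=0$.
\end{lemma}
\begin{proof}
Any choice of $uz$ preserves (N1). Let $X'$ be a vertex set of the new network, and let $X=X'-z'$. The new value of $f$ on $X'$ is
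\[
\begin{cases}
f(X)&\text{if $X'$ contains both or neither of $z,z'$},\\
\rho(X)-[y\in X]+[u\notin X]+\rk(I_X\cup I_z)&\text{if it contains only $z'$},\\
f(X)+[y\in X]-[u\notin X]&\text{if it contains only $z$}.
\end{cases}
\]
It therefore suffices to find an in-neighbor $u$ of $z$ that lies in no member of $\cA$ and in every member of $\cB$, where
\[
\cA=\{X\text{ tight}\mid y\in X,\ z\notin X,\ I_z\subseteq\spn(I_X)\},\qquad
\cB=\{Y\text{ tight}\mid z\in Y,\ y\notin Y\}.
\]
By Lemma~\ref{lem:uncross}, $\cA$ is closed under union and $\cB$ under intersection. Let $X$ be the largest member of $\cA$ and $Y$ the smallest member of $\cB$, when these exist. By (N1), $z$ has an in-neighbor.

If $X$ exists, then $z$ has an in-neighbor outside $X$, since otherwise $f(X+z)\le f(X)-1$, contrary to (N2). If $Y$ exists, then $z$ has an in-neighbor in $Y$. Indeed, otherwise $f(Y-z)\le f(Y)-\rho(z)+\sigma(z)-1<f(Y)$, although $d^*(Y-z)=d^*(Y)$.

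If both exist, the arc $zy$ rules out (a) of Lemma~\ref{lem:uncross}. So $Y\setminus X\in\cB$, and $X\cap Y=\emptyset$ by minimality. In this case any in-neighbor of $z$ in $Y$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
We start from the packing without arcs and extend it, keeping every $B_v$ independent.

A {\em route} is either a single arc or a concatenation $Q_1Q_2$ of two arc-disjoint routes, where the head of $Q_1$ is the tail of $Q_2$. We require that neither end of a route occur as an inner vertex of it. The two ends may coincide, in which case the route is {\em closed}.

Let $Q$ be a route of unused arcs with head $v$. Let $Z$ be a flat such that $B_v\subseteq Z$ and $B_w\not\subseteq Z$ for some vertex $w$ of $Q$. We define an operation, the {\em request} $(Q,Z)$, with three properties: it uses only arcs of $Q$, it changes only the sets of the inner vertices and of $v$, and it adds to $B_v$ an element outside $Z$.
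\begin{itemize}
\item If $Q$ is an arc $uv$, choose $x\in B_u\setminus Z$ and add $uv$ to $T_x$. The set $B_v+x$ is independent.
\item If $Q=Q_1Q_2$ and $B_w\not\subseteq Z$ for some vertex $w$ of $Q_2$, perform $(Q_2,Z)$.
\item If $Q=Q_1Q_2$ and there is no such vertex, perform $(Q_1,Z)$. This leaves $B_v$ unchanged and gives the tail of $Q_2$ an element outside $Z$. Then perform $(Q_2,Z)$.
\end{itemize}

Let $U\subseteq V$, and let $\cQ$ be a set of arc-disjoint routes of unused arcs, each with both ends and no inner vertex in $U$. The network $N(U,\cQ)$ has vertex set $U\cup\cQ$, and has arcs $uQ$ and $Qv$ for each route $Q$ from $u$ to $v$. A vertex $u\in U$ has $I_u=B_u$ and keeps its demand. A route $Q$ has demand $0$, and $I_Q$ is the union of the sets $B_w$ over its inner vertices $w$.

Initially $N(V,A)$ is a subdivision of $D$. It is feasible, because each arc of $D$ entering $X\cap V$ yields an arc of the network entering $X$. So the theorem follows from the next claim.

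\begin{claim}
If $N(U,\cQ)$ is feasible, then some sequence of requests to distinct routes of $\cQ$ achieves $|B_u|\ge d(u)$ for all $u\in U$.
\end{claim}

We use induction on $|U|+|\cQ|$. The case $U=\emptyset$ is trivial.

{\em Case 1: some $Q\in\cQ$ is closed, with end $z$.} Consider the tight sets that contain $z$ but not $Q$. If there are none, deleting $Q$ preserves feasibility. Otherwise their union $X$ is tight by Lemma~\ref{lem:uncross}. Put $Z=\spn(I_X)$. We have $I_Q\not\subseteq Z$, since otherwise $f(X+Q)=f(X)-1$. Perform the request $(Q,Z)$ and delete $Q$. The deletion lowers $\rho$ only on sets containing $z$, and only by one. Each tight set among these lies in $X$, so its rank has increased. Condition (N1) is preserved as well. In both situations we apply induction to $N(U,\cQ-Q)$.

{\em Case 2: no route of $\cQ$ is closed.} There is a vertex $z$ of least demand in $U$ with $\sigma(z)\le\rho(z)$. This follows from (N1) if the least demand is less than $k$, and from $\sum_{u\in U}\sigma(u)=\sum_{u\in U}\rho(u)$ otherwise. By (N2),
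\begin{equation}\label{eq:z}
|B_z|+\rho(z)\ge d(z).
\end{equation}

In the network, lower the demand of $z$ to $0$, and apply Lemma~\ref{lem:split} to each arc leaving $z$ in turn. This pairs every route $Q_2$ with tail $z$ with its own route $Q_1$ with head $z$. Delete $z$ and then the unpaired routes with head $z$. These vertices have no leaving arcs when they are deleted, so feasibility is preserved. Finally contract each path $Q_1,z',Q_2$ to one vertex carrying the union of the three sets, which also preserves feasibility. The result is $N(U-z,\cQ')$, where $\cQ'$ consists of the concatenations $Q_1Q_2$ and the routes of $\cQ$ that avoid $z$.

By induction, requests to distinct routes of $\cQ'$ achieve $|B_u|\ge d(u)\ge d(z)$ for all $u\in U-z$. By definition they amount to requests to distinct routes of $\cQ$. Each of the $\rho(z)$ routes with head $z$ has either been requested, and has then enlarged $B_z$, or is still entirely unused. As long as $|B_z|<d(z)$, an unused one $Q$ remains by \eqref{eq:z}. Its tail $u$ has $|B_u|>|B_z|$, so the request $(Q,\spn(B_z))$ can be performed. Repeating this, we reach $|B_z|\ge d(z)$.
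\end{proof}

\begin{proof}[Proof of the sufficiency of Theorem~\ref{thm:demand}]
By (D1)--(D3) and Proposition~\ref{prop:hakimi}, $G$ has an orientation with $\rho(v)=d(v)-|R_v|$ for all $v$. It satisfies \eqref{eq:cut} by Lemma~\ref{lem:count}, and \eqref{eq:deg} says that $\sigma(v)\le\rho(v)$ whenever $d(v)<k$. Theorem~\ref{thm:directed} gives a packing with independent sets $B_v$ such that
\[
d(v)\le|B_v|\le|R_v|+\rho(v)=d(v).
\]
Hence $|B_v|=d(v)$ and every edge is used.
\end{proof}

Theorem~\ref{thm:directed} also applies to the digraph obtained by directing each edge both ways, and to an Eulerian orientation. This gives the following, with no bound on the degrees.

\begin{corollary}\label{cor:two}
Let $d$ be any demand function, and let every $R_v$ be independent. If $|\delta(X)|\ge d^*(X)-\rk(R_X)$ for all $X$, then there are trees $(T_x)_{x\in R}$, using each edge at most twice in total, such that every $B_v$ is independent and $|B_v|\ge d(v)$. If all degrees are even and $|\delta(X)|\ge2(d^*(X)-\rk(R_X))$ for all $X$, the trees can be chosen edge-disjoint.
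\end{corollary}

\section{Proof of Theorem~\ref{thm:terminal}}\label{sec:terminal}
For $Y\subseteq S$ let $p(Y)=k-\rk(R_Y)$. This function is supermodular, and $p(S)=0$. For a partition $\cP$ of a non-empty set $Z\subseteq S$, put
\[
q(\cP)=\sum_{Y\in\cP}p(Y)-p(Z),\qquad m(\cP)=|\cP|-1.
\]
Since $\rk(R_Z)\le\sum_{Y\in\cP}\rk(R_Y)\le\rk(R_Z)+k\,m(\cP)$, the integer $q(\cP)$ satisfies
\begin{equation}\label{eq:q}
0\le q(\cP)\le k\,m(\cP).
\end{equation}
We shall prove the following stronger statement.

\begin{theorem}\label{thm:paths}
Under the hypotheses of Theorem~\ref{thm:terminal}, $G$ has a family of edge-disjoint $S$-paths whose pattern $H$ satisfies $e_H(\cP)\ge q(\cP)$ for every partition $\cP$ of $S$.
\end{theorem}

To deduce Theorem~\ref{thm:terminal}, apply Proposition~\ref{prop:dual} to $H$ and replace the edges of $H$ by their paths. Each tree becomes a connected subgraph with the same terminals, and we take a spanning tree of it. To deduce Corollary~\ref{cor:steiner}, let $\cM$ be the free matroid on $k$ copies of one terminal. Then $H$ has $k$ edge-disjoint spanning trees, and these give the connectors.

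We may assume $|S|\ge2$. We fix integers $L,a,b$ as follows.
\begin{itemize}
\item In case (i), $L$ is the least even integer with $L\ge2$ and $2^L\ge k$, and $a=3$, $b=12(L+1)^2$. Note that $L\le\log_2k+2$.
\item In case (ii), $L=2$, $a=76$ and $b=0$.
\end{itemize}
Fix $s\in S$, and for $X\subseteq V$ meeting $S$ define
\[
h(X)=a\,p(X\cap S)+b\,[s\notin X].
\]
In both cases $G$ {\em covers} $h$, meaning that $|\delta(X)|\ge h(X)$ for every $X$ meeting $S$. In this section, such a set is {\em tight} if $|\delta(X)|=h(X)$. In particular $V$ is tight.

\subsection{A Laminar Family of Tight Sets}
\begin{lemma}\label{lem:cubic}
It suffices to prove the conclusion of Theorem~\ref{thm:paths} for graphs that cover $h$ and have the following properties:
\begin{description}
\item[(G1)] every edge lies in $\delta(X)$ for some tight $X$;
\item[(G2)] every non-terminal has degree three and three distinct neighbors;
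\item[(G3)] for tight $X$, every non-terminal is incident with at most one edge of $\delta(X)$.
\end{description}
\end{lemma}
\begin{proof}
By Menger's theorem, covering $h$ means that there are $h(Y)$ edge-disjoint paths between $Y$ and $S\setminus Y$, for every non-empty $Y\subsetneq S$.

Replace each non-terminal $v$ of degree at least four as follows. For each edge $e$ at $v$, take a new path with one vertex $(e,f)$ for each other edge $f$ at $v$, and attach $e$ to one end of this path. Then join $(e,f)$ to $(f,e)$ for all pairs $e,f$. The new vertices are non-terminals of degree at most three. Any disjoint pairs of edges at $v$ can be linked by disjoint paths through the new vertices, so $h$ is still covered.

Next, as long as $h$ remains covered, delete edges, delete isolated non-terminals, and suppress non-terminals of degree two that have distinct neighbors. Edge-disjoint $S$-paths in the final graph yield edge-disjoint $S$-paths of $G$ with the same ends.

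The final graph satisfies (G1), because $h$ is integer-valued and no edge can be deleted. At most half of the edges at a non-terminal lie in the cut of a tight set, since otherwise moving it to the other side would make the cut smaller. This gives (G3). Together with (G1), it also excludes non-terminals of degree one and parallel edges at non-terminals. Suppressing a vertex of degree two preserves covering, so (G2) follows.
\end{proof}

From now on $G$ is such a graph. Let $\cL_0$ be a maximal laminar family of tight sets. It contains $V$.

\begin{lemma}\label{lem:laminar}
Every edge lies in $\delta(X)$ for some $X\in\cL_0$.
\end{lemma}
\begin{proof}
Given an edge $e$, choose a tight set $Y$ with $e\in\delta(Y)$ that crosses as few members of $\cL_0$ as possible. If it crosses none, then $Y\in\cL_0$. Suppose that it crosses $X\in\cL_0$.

If $X\cap Y$ meets $S$, then $h(X)+h(Y)\le h(X\cap Y)+h(X\cup Y)$. By submodularity of the cut function, $X\cap Y$ and $X\cup Y$ are tight, and no edge joins $X\setminus Y$ and $Y\setminus X$. If $X\cap Y$ misses $S$, then $h(X\setminus Y)=h(X)$ and $h(Y\setminus X)=h(Y)$. By posimodularity of the cut function, $X\setminus Y$ and $Y\setminus X$ are tight, and no edge joins $X\cap Y$ and $V\setminus(X\cup Y)$.

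In each case $e$ lies in the cut of one of the two new tight sets. A member of $\cL_0$ is contained in $X$, contains $X$, or is disjoint from $X$. In each of these positions, if it crosses one of the new sets, then it crosses $Y$. Moreover $X$ crosses neither new set. This contradicts the choice of $Y$.
\end{proof}

Let $\cL$ be $\cL_0$ together with the singletons of the terminals. For a non-terminal $v$, let $X(v)$ be the smallest member of $\cL$ containing $v$. By Lemma~\ref{lem:laminar}, adjacent non-terminals $u,v$ have $X(u)\ne X(v)$. So each edge at $v$ either goes to a child of $X(v)$ or leaves $X(v)$. We call it a {\em down edge} or an {\em up edge} of $v$ accordingly. By (G2) and (G3), $v$ has at most one up edge, and its down edges go to distinct children. In particular, every member of $\cL$ other than a singleton has at least two children.

An edge that is not a down edge of any non-terminal joins two children of a member $X$ of $\cL$. We call it a {\em top edge} at $X$. A {\em link} at $X$ is either
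\begin{itemize}
\item a top edge at $X$, which is given the weight $2/3$, or
\item a pair of down edges of a non-terminal $v$ with $X(v)=X$, which is given the weight $1/3$.
\end{itemize}
Each link at $X$ {\em joins} two distinct children of $X$. Let $w^0$ denote these weights.

A {\em hierarchy} is a laminar family of non-empty subsets of $S$ that contains $S$ and all singletons. A {\em split} of a member $Z$ is a partition of $Z$ into at least two parts, each of which is a union of children of $Z$. A {\em refinement} of a hierarchy is obtained by repeatedly adding a union of children of some member.

The sets $X\cap S$ with $X\in\cL$ form a hierarchy $\cH_0$ with the same tree structure as $\cL$. For each link, choose a terminal in each of the two children that it joins, and regard the link as an edge between these terminals. For weights $y$ on the links and a partition $\cP$ of $Z\subseteq S$, let $y(\cP)$ be the total weight of the links with both ends in $Z$ that join different parts.

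Let $\cP$ be a split in a refinement of $\cH_0$. Its parts are unions of children of a single member of $\cH_0$, and $y(\cP)$ counts only links at that member. Hence
\begin{equation}\label{eq:indep}
\text{for such a split, $y(\cP)$ does not depend on the choice of terminals.}
\end{equation}

\begin{lemma}\label{lem:frac}
Every split $\cP$ in $\cH_0$ satisfies $3\,w^0(\cP)\ge a\,q(\cP)+b\,m(\cP)$.
\end{lemma}
\begin{proof}
Let $\cP$ be a split of $X\cap S$, where $X\in\cL$. The set $X$ is tight. For $Y\in\cP$, let $\hat Y$ consist of the children of $X$ whose terminals lie in $Y$, together with those non-terminals $v$ with $X(v)=X$ that have at least two down edges to these children. Then
\[
\sum_{Y\in\cP}|\delta(\hat Y)|-|\delta(X)|\ \ge\ \sum_{Y\in\cP}h(Y)-h(X)\ =\ a\,q(\cP)+b\,m(\cP).
\]
We show that the left-hand side equals $3w^0(\cP)$. An edge inside a child, or from a child to the outside of $X$, contributes $0$. A top edge at $X$ contributes $2$ if it joins different parts, and $0$ otherwise. The remaining edges that meet $X$ fall into disjoint triples, one at each non-terminal $v$ with $X(v)=X$.

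If $v$ has an up edge, its triple contributes $0$ or $1$, according as its down edges go to one or two parts. If $v$ has no up edge, its triple contributes $0$, $2$ or $3$, according as its down edges go to one, two or three parts. In every case this is the number of links at $v$ that join different parts.
\end{proof}

\subsection{Local Choices}
Call the top edges and the non-terminals {\em nodes}. If a non-terminal $v$ has an up edge $e$, its {\em parent} is $e$ when $e$ is a top edge, and otherwise it is the non-terminal $u$ of which $e$ is a down edge. In the latter case $X(u)\supsetneq X(v)$. So the nodes form a rooted forest. The nodes of depth $0$ are the top edges and the non-terminals without an up edge. Every node of positive depth is a non-terminal with exactly two down edges.

Each node makes a {\em choice}, which is a point of a simplex. A top edge $e$ chooses $\theta_e\in[0,1]$. A non-terminal $v$ chooses a probability distribution $(\theta_{v,f})_f$ on its down edges. A choice is {\em integral} if it is a vertex of its simplex. In order of increasing depth, define $\zeta:E\to[0,1]$ by
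\begin{equation}\label{eq:zeta}
\zeta(e)=\theta_e\ \text{ for a top edge $e$},\qquad
\zeta(f)=\theta_{v,f}\,\bigl(1-\zeta(\mathrm{up}(v))\bigr)\ \text{ for a down edge $f$ of $v$}.
\end{equation}
Here $\mathrm{up}(v)$ is the up edge of $v$, and $\zeta(\mathrm{up}(v))$ is read as $0$ if there is none. The values of $\zeta$ on the three edges at any non-terminal sum to $1$.

Define $w_\ell=1-\zeta(e)$ if the link $\ell$ is a top edge $e$. If $\ell$ is a pair of edges at $v$, define $w_\ell=\zeta(f)$, where $f$ is the third edge at $v$. The {\em initial choices} are $\theta_e=1/3$ and the uniform distributions. For these, $\zeta\equiv1/3$ and $w=w^0$.

\begin{lemma}\label{lem:integral}
If all choices are integral, then the links with $w_\ell=1$ extend to edge-disjoint $S$-paths, one for each such link. The path of a link has one end in each of the two children that the link joins.
\end{lemma}
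\begin{proof}
Delete the edges with $\zeta=1$. Every non-terminal then has degree two, and $w_\ell=1$ exactly when the edges of $\ell$ survive. Follow such a link into one of the children $C$ that it joins. If we arrive at a non-terminal $u$, then $X(u)\subseteq C$, and we have arrived through the up edge of $u$. The other surviving edge at $u$ is therefore a down edge, and we continue along it. We pass to smaller and smaller members of $\cL$, and stop at a terminal of $C$.

Doing this on both sides gives an $S$-path. It contains no other link, because outside $\ell$ it uses no top edge and no two down edges of the same vertex. Distinct $S$-paths are edge-disjoint, since the non-terminals have degree two.
\end{proof}

The weight $w_\ell$ may depend on arbitrarily many choices, so we replace it by a truncated weight $y_\ell$. For a link belonging to a node of depth at most $L$, put $y_\ell=w_\ell$. A node $v$ of larger depth has exactly one link $\ell$, and $w_\ell=\zeta(\mathrm{up}(v))$. Let $v=v_0,v_1,\dots,v_L$ be $v$ and its successive ancestors, and let $e_j=\mathrm{up}(v_j)$. Define $y_\ell$ by evaluating $\zeta(e_0)$ through \eqref{eq:zeta} with $\zeta(e_L)$ replaced by $0$. Since $L$ is even,
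\begin{equation}\label{eq:trunc}
w_\ell-y_\ell=\zeta(e_L)\prod_{j=1}^{L}\theta_{v_j,e_{j-1}}.
\end{equation}

Divide the nodes into $L$ {\em classes} according to their depth modulo $L$, and put $\Delta=3(L+1)$.

\begin{lemma}\label{lem:local}
The truncated weights have the following properties.
\begin{description}
\item[(a)] $0\le y\le w$ for all choices, and $y\ge(1-2^{-L})w^0$ for the initial choices.
\item[(b)] Fix arbitrary choices at the nodes outside one class. Then each $y_\ell$ is an affine function of the choice of at most one node of the class. Let $c_\ell$ be the maximum of this function minus its minimum. For each node of the class, the sum of $c_\ell$ over the links depending on it is at most $\Delta$.
\end{description}
\end{lemma}
\begin{proof}
The recursion \eqref{eq:zeta} keeps all values in $[0,1]$, so (a) follows from \eqref{eq:trunc}. Each $y_\ell$ depends on at most $L$ nodes, which have consecutive depths, and it is affine in the choice of each. This gives the first assertion of (b).

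Fix a node $i$. Its choice affects at most three links of its own, each by at most $1$. Any other affected link belongs to a descendant $v_0$ of $i$ at some distance $t$ with $1\le t\le L$. With ancestors $v_j$ and up edges $e_j$ as above, \eqref{eq:zeta} gives
\[
c_\ell\le\prod_{j=1}^{t-1}\theta_{v_j,e_{j-1}}.
\]
For $t=1$ these bounds sum to at most $3$, since $i$ is the parent of at most three nodes. Their sum does not increase from $t$ to $t+1$, since each choice $(\theta_{v,f})_f$ sums to $1$. The total is at most $3+3L$.
\end{proof}

\subsection{Rounding}
\begin{lemma}\label{lem:round}
Let $\cH$ be a refinement of $\cH_0$, and let $g=\alpha q+\beta m$ with $\alpha,\beta\in\mathbb R$. Suppose that the current choices satisfy $y(\cP)\ge g(\cP)$ for every split in $\cH$. Given a class, we can make all its choices integral, keep the other choices, and refine $\cH$, so that $y(\cP)\ge g(\cP)-\Delta$ for every split in the refinement.
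\end{lemma}
\begin{proof}
We change the choices of the class and the hierarchy step by step. A choice that has become integral is never changed again. For a member $Z$ with $|Z|\ge2$, let $\Lambda_Z$ be the set of links joining two different children of $Z$. These sets are pairwise disjoint, and a split of $Z$ counts only links of $\Lambda_Z$. The {\em load} of $Z$ is the sum of $c_\ell$ over those $\ell\in\Lambda_Z$ that depend on a non-integral choice of the class.

Initially all members with at least two elements are {\em active}. We maintain that $y(\cP)\ge g(\cP)$ for every split of an active member. While an active member exists, we perform the first applicable step below.

{\em Step 1.} If an active member $Z$ has load at most $\Delta$, make it inactive. Its children will not change again, and from now on $y(\cP)$ can change by at most $\Delta$ in total for each split $\cP$ of $Z$.

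{\em Step 2.} Suppose that an active member $Z$ has a split $\cP$, other than its partition into children, with $y(\cP)=g(\cP)$. Add the parts of $\cP$ that are not children of $Z$ as new active members. The splits of $Z$ in the new hierarchy were already splits before. Let $\cP'$ be a split of a new member $Y$. Then $\cP''=(\cP-Y)\cup\cP'$ was a split of $Z$, and
\[
y(\cP')=y(\cP'')-y(\cP)\ge g(\cP'')-g(\cP)=g(\cP').
\]
So the invariant is preserved.

{\em Step 3.} Now every active member has load greater than $\Delta$. By Lemma~\ref{lem:local}(b), there are fewer active members than non-integral choices in the class. Let $\Phi$ be the product of the smallest faces containing these choices. Its dimension exceeds the number of active members, and $y$ is affine on it. Hence there is a non-zero direction in $\Phi$ along which $\sum_{\ell\in\Lambda_Z}y_\ell$ is constant for every active $Z$. The inequality for the partition of $Z$ into children is unaffected by this direction. All other inequalities of active members are strict, because Step 2 does not apply. Move in this direction until a choice reaches a smaller face or Step 2 becomes applicable.

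The process ends, since a hierarchy has fewer than $2|S|$ members and the dimensions of the faces never increase. When no member is active, make the remaining choices of the class integral arbitrarily. The bound in Step 1 gives the conclusion.
\end{proof}

The last lemma passes from splits to arbitrary partitions.

\begin{lemma}\label{lem:glue}
Let $H$ be a graph on $S$, and let $\cH$ be a hierarchy such that $e_H(\cP)\ge q(\cP)$ for every split in $\cH$. Then this inequality holds for every partition $\cP$ of every member $Z$ of $\cH$.
\end{lemma}
\begin{proof}
We use induction on $|Z|$ and, for fixed $Z$, on $|\cP|$. If every child of $Z$ lies in one part, then $\cP$ is a split or $\cP=\{Z\}$, and we are done.

Otherwise some child $C$ meets exactly the parts $Y_1,\dots,Y_t$, where $t\ge2$. Let $\cP'$ be obtained from $\cP$ by merging these parts, and let $\cP_C=\{C\cap Y_1,\dots,C\cap Y_t\}$. Supermodularity gives, for each $j$,
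\[
p(C\cup Y_1\cup\dots\cup Y_{j-1})+p(Y_j)\le p(C\cap Y_j)+p(C\cup Y_1\cup\dots\cup Y_j).
\]
Summing over $j$ yields $q(\cP)\le q(\cP')+q(\cP_C)$. The edges counted by $e_H(\cP')$ and by $e_H(\cP_C)$ are distinct, and all are counted by $e_H(\cP)$. Induction applied to $\cP'$ and $\cP_C$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
By Lemmas~\ref{lem:frac} and~\ref{lem:local}(a), the initial choices satisfy
\[
y(\cP)\ge\tfrac13(1-2^{-L})\bigl(a\,q(\cP)+b\,m(\cP)\bigr)
\]
for every split in $\cH_0$. Apply Lemma~\ref{lem:round} to each of the $L$ classes in turn.

In case (i), since $m(\cP)\ge1$ for a split, each application lowers the coefficient of $m$ by at most $\Delta$. We end with integral choices and a refinement $\cH$ of $\cH_0$ in which every split satisfies
\begin{align*}
y(\cP)&\ge(1-2^{-L})\,q(\cP)+\bigl(4(1-2^{-L})(L+1)^2-3L(L+1)\bigr)\,m(\cP)\\
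&\ge q(\cP)-2^{-L}k\,m(\cP)+3(L+1)\,m(\cP)\ \ge\ q(\cP).
\end{align*}
Here we used \eqref{eq:q}, $2^{-L}\le1/4$ and $2^L\ge k$.

In case (ii) we start with $y(\cP)\ge19\,q(\cP)$, and $\Delta=9$. Since $y\ge0$ and $q(\cP)$ is a non-negative integer, each of the two applications lowers the coefficient of $q$ by at most $9$. Again we end with $y(\cP)\ge q(\cP)$ for every split in a refinement $\cH$.

Let $H$ be the pattern of the paths given by Lemma~\ref{lem:integral}. By \eqref{eq:indep} and Lemma~\ref{lem:local}(a),
\[
e_H(\cP)=w(\cP)\ge y(\cP)\ge q(\cP)
\]
for every split in $\cH$. Lemma~\ref{lem:glue} with $Z=S$ finishes the proof.
\end{proof}

\section{Sharpness}\label{sec:sharp}
In both examples below, each root has a label in $\{1,\dots,k\}$, and a set of roots is independent when its labels are distinct.

\begin{proposition}\label{prop:deg}
For every $n\ge1$ there is an instance that satisfies (D1)--(D3) but has no decomposition as in Theorem~\ref{thm:demand}, and in which the only vertex $z$ with $d(z)<k$ has $d(z)-|R_z|=n$ and degree $2n+1$.
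\end{proposition}
\begin{proof}
Let $k=n+1$ and $V=\{s,z,u_1,\dots,u_k\}$. Join $z$ to $s$ by $n$ parallel edges and to each $u_i$ by one edge. Place at $s$ one root of each label, at $u_i$ one root of each label other than $i$, and at $z$ no root. Let $d(z)=n$, and let $d=k$ elsewhere.

Orient the edges from $s$ to $z$ and from $z$ to each $u_i$. Then $\rho(v)=d(v)-|R_v|$ for all $v$, so (D3) holds, and (D1) is clear. A set containing $s$ or two of the $u_i$ has roots of rank $k$. A set avoiding $s$ and containing exactly one $u_i$ has roots of rank $k-1$ and is entered by an arc. Finally $\rho(z)=n$. So \eqref{eq:cut} holds, and (D2) follows from Lemma~\ref{lem:count}.

However, each $u_i$ must lie in a tree whose root has label $i$, and this tree contains $z$. Hence $|B_z|\ge k>d(z)$.
\end{proof}

\begin{proposition}\label{prop:three}
For every positive multiple $k$ of $3$, there is an instance with all roots in $S$ and every $R_v$ independent such that
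\[
|\delta(X)|\ge k-1\quad\text{and}\quad k-\rk(R_X)\le k/3\qquad\text{for every $X$ separating $S$},
\]
but no packing gives a base to every terminal.
\end{proposition}
\begin{proof}
Let $G=K_{3,k-1}$, and let $S=\{u_1,u_2,u_3\}$ be the side with three vertices. Divide the labels into three sets $J_1,J_2,J_3$ of size $k/3$. Place at $u_i$ one root of each label outside $J_i$. The displayed inequalities are clear.

For each label $j\in J_i$, some tree with label $j$ must join $u_i$ to another terminal. This gives $k$ distinct trees, each of which uses two edges at some non-terminal. A non-terminal has degree three, so it can serve only one of these trees. There are only $k-1$ non-terminals.
\end{proof}

Thus, for any $c<3$, the condition $|\delta(X)|\ge c\,(k-\rk(R_X))+o(k)$ does not suffice. In particular, the natural matroid analogue of Kriesell's conjecture, with factor $2$, is false. The factor $2$ does suffice when $S=V$, by Proposition~\ref{prop:dual}.

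\section{Concluding Remarks}\label{sec:concl}
We have extended the decomposition theorem of Katoh and Tanigawa to non-uniform demands under a sharp degree bound, and we have found the optimal factor of connectivity for terminal packings in arbitrary graphs. Three questions are not settled here.

First, we do not know whether the term $O(\log^2k)$ in Theorem~\ref{thm:terminal} can be replaced by a constant. By~\cite{CKKV}, it cannot be dropped altogether from Theorem~\ref{thm:paths}.

Second, Theorem~\ref{thm:terminal} covers only the demands $0$ and $k$, with all roots at terminals. For arbitrary demands in arbitrary graphs we have only Corollary~\ref{cor:two}, in which an edge may be used twice. It would be interesting to obtain edge-disjoint trees in that generality with the factor $3+o(1)$.

Third, Corollary~\ref{cor:steiner} does not reach Kriesell's conjectured bound $2k$. The examples of West and Wu show that $S$-paths alone cannot give a factor below $3$. Further progress must use trees that branch at non-terminals, and by Proposition~\ref{prop:three} it cannot extend to all matroids.

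\end{document}
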